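# Multiple Jump Retraction: A Distributed Algorithm for the Lovász Local Lemma in poly(log log n) Rounds at Every Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article studies the distributed Lovász local lemma. The task is to avoid $n$ bad events using local communication only, where each event has probability at most $p$ and shares variables with at most $d$ others. Under the usual polynomial criterion, existing algorithms are fast when $d$ is very small or very large, but need order $\log n/\log\log n$ rounds when $d$ is about $\log n$. Whether $\mathrm{poly}(\log\log n)$ rounds suffice at every degree has been an open problem. We show that they do. If $p(d+1)^{164}\le 1$, our Multiple Jump Retraction algorithm solves any instance in $O((\log\log n)^{5.33})$ rounds with high probability. The algorithm makes many local repairs at once and treats their collisions as a much rarer instance of the same problem. We give applications to vertex splitting and to error reduction for local algorithms.

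## 1 Introduction

This article presents a new distributed algorithm for the Lovász local lemma (Erdős and Lovász, 1975). We consider independent random variables and $n$ bad events, each of probability at most $p$ and each sharing variables with at most $d$ other events. Every event is a processor that communicates with those other events. Together, the processors must find values for the variables under which no bad event occurs. As is standard, we assume a *polynomial criterion* $p\le d^{-c}$ for a sufficiently large constant $c$.

The problem has a central place in distributed computing. On graphs of bounded degree, every sublogarithmic algorithm for a locally checkable problem can be sped up to the complexity of the local lemma (Chang and Pettie, 2019). That complexity is $\Omega(\log\log n)$ rounds (Brandt et al., 2016). Algorithms for the problem belong to two families: resampling and shattering.

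Resampling algorithms repeatedly redraw the variables of events that occur. The algorithm of Moser and Tardos (2010) takes $O(\log^2 n)$ rounds. Under a polynomial criterion, that of Chung, Pettie and Su (2017) takes $O(\log n/\log d)$ rounds. Davies-Peck (2025) showed that the average node can finish in $O(\log\log n)$ rounds, but the last node still needs $O(\log n/\log d)$.

Shattering algorithms go back to Beck (1991) and Molloy and Reed (1998). They fix most variables at random, so that the rest of the instance falls into small pieces. Fischer and Ghaffari (2017) gave a distributed version which, combined with Rozhoň and Ghaffari (2020), takes $O(d^2)+\mathrm{poly}(\log\log n)$ rounds. Davies (2023) reduced the first term to $O(d/\log d)$. This term arises because only a few variables around each event are fixed at a time. It has been removed for tree-structured instances (Chang et al., 2020), and for events that are insensitive to partial resampling (Ghaffari, Harris and Kuhn, 2018; Davies, 2023).

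For general instances, both families take order $\log n/\log\log n$ rounds when $d$ is about $\log n$. To our knowledge, this is the best previous bound that holds for all degrees. The shattering literature thus leaves open whether the dependence on $d$ can be removed in general.

Our approach resembles the Multiple Jump MCMC algorithm of Vogels et al. (2026), a relative of tau-leaping (Gillespie, 2001). Those authors take a process on a binary space that makes one local move at a time, and make all moves simultaneously, each with a probability of order $\varepsilon$. Errors then come only from moves that coincide. They are of higher order in $\varepsilon$ and disappear along a sequence $\varepsilon_s\to0$. We make simultaneous moves in the process that repairs a random assignment. The new step is to show that coinciding repairs form another repair problem of the same kind, with a far smaller $\varepsilon$. Iterating gives an algorithm that takes $O((\log\log n)^{5.33})$ rounds for every $d$ (Theorem 3.3). This answers the question above and comes within a polynomial of the lower bound.

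The article is organized as follows. Section 2 describes the model and the repair process. Section 3 contains the algorithm and its guarantees. Section 4 gives two applications, and Section 5 concludes. The longer proofs are in Supplementary Material A.

## 2 Preliminaries

**The local lemma:** We are given independent random variables with finite ranges, and bad events $B_v$ for $v\in V$, where $|V|=n$. Each event is determined by a specified set of variables and has probability at most $p$. The *dependency graph* $G$ on $V$ joins two events if their sets of variables intersect. Let $d\ge2$ be an upper bound on its degree, and put $D:=d+1$. We assume throughout that
$$p\le D^{-164}. \tag{1}$$

We write $N_r(v)$ for the ball of radius $r$ around $v$ in $G$, and $N_r(K):=\bigcup_{v\in K}N_r(v)$. Note that
$$|N_r(v)|\le 1+d+\dots+d^r\le D^r, \tag{2}$$
where the last inequality is strict for $r\ge2$. A set is *$r$-separated* if its pairwise distances in $G$ exceed $r$.

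**The LOCAL model:** The nodes of $G$ communicate in synchronous rounds, with no limit on message size or local computation (Linial, 1992). Each node has a unique identifier of $O(\log n)$ bits. It knows $n$, $d$, its own event and the distributions of its variables.

We assign each variable to the node with the smallest identifier among those that use it, and write $X_v$ for the tuple of variables assigned to $v$. The tuples $X=(X_v)_{v\in V}$ are independent, and $B_v$ is determined by $(X_u)_{u\in N_1(v)}$.

*With high probability* means with probability $1-O(n^{-\kappa})$, for an arbitrary constant $\kappa\ge1$ fixed in advance. We assume that $n$ is large and put
$$\nu:=\lceil 3(\kappa+2)\ln n\rceil .$$

**Retraction:** Suppose that all variables have been sampled. To *retract* a set $U\subseteq V$ is to discard $X_u$ for all $u\in U$. Define
$$F_0(v,U):=\left\{\Pr(B_v\mid X_u,\ u\notin U)>D^{-4}\right\}. \tag{3}$$
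We call $U$ *safe* if $F_0(v,U)$ occurs for no $v$. Retracting a safe set leaves a new instance of the local lemma on the discarded variables. The set $V$ is safe, but we want a safe set that is sparse.

**Tests:** We need only three properties of (3). A *test with radius $\rho$ and error $\delta$* is a family of events $F(v,U)$, indexed by $v\in V$ and $U\subseteq V$, that satisfies:

- **(T1) Locality.** Whether $F(v,U)$ occurs depends on $U$ and $X$ only through $U\cap N_\rho(v)$ and $(X_u)_{u\in N_\rho(v)}$.
- **(T2) Covering.** If $N_\rho(v)\subseteq U$, then $F(v,U)$ does not occur.
- **(T3) Rarity.** For every fixed $v$ and $U$, we have $\Pr(F(v,U))\le\delta$.

A set $U$ *passes* the test if $F(v,U)$ occurs for no $v$. Note that (T3) says nothing about sets $U$ that depend on $X$.

**Lemma 2.1.** *The family $F_0$ is a test with radius $1$ and error $D^{-160}$.*

*Proof.* Locality holds because $B_v$ is determined by $(X_u)_{u\in N_1(v)}$. If $N_1(v)\subseteq U$, the conditional probability in (3) equals $\Pr(B_v)\le D^{-4}$, which gives covering. For fixed $U$, this conditional probability has mean at most $p$. Markov's inequality and (1) give rarity. ∎

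**A birth process:** The sets $U$ form the binary space $\{0,1\}^V$, on which there is a natural birth process. Start from $U=\emptyset$, and let each node $v$ for which $F_0(v,U)$ occurs add $N_1(v)$ to $U$ at rate one. By (T2), every move enlarges $U$, so the process ends in a safe set. However, a move can cause failures at nearby nodes, and these can cause further failures. The difficulty is to reach a safe set without following such chains step by step.

**Scattered sets:** We call $W\subseteq V$ *$\sigma$-scattered* if no component of the induced graph $G[W]$ contains $\nu$ nodes whose pairwise distances in $G[W]$ exceed $\sigma$. Known techniques solve problems quickly on such sets. The next lemma records what we need, and is proved in Supplementary Material A.1.

**Lemma 2.2.** *Let $\sigma\ge\ln\nu$ be an integer, and let $W$ be $\sigma$-scattered. Suppose that every node knows $\sigma$ and its own membership of the sets involved. With high probability, each of the following tasks takes at most $\sigma(\log\log n)^{3+o(1)}$ rounds.*

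*(i) Given $A\subseteq V$ and $1\le r\le\sigma$ with $N_r(A)\subseteq W$, find a maximal $r$-separated subset of $A$.*

*(ii) Given a safe set $U$ with $N_1(U)\subseteq W$, find new values for the retracted variables such that no bad event occurs.*

## 3 Proposed Approach

We replace the birth process by a few multiple jumps, each of which retracts many balls at once. We first define these jumps and state the algorithm. We then give a theorem for a single jump and a theorem for the whole sequence, and deduce the running time. The section ends with some remarks.

### 3.1 Our Algorithm

For $j=0,1,2,\dots$, define a radius, a collision threshold and a jump probability by
$$\rho_j:=5^j,\qquad a_j:=10\cdot2^{2^j},\qquad \varepsilon_j:=D^{-4a_j\rho_j}. \tag{4}$$
Since $a_0=20$ and $a_{j+1}=a_j^2/10$, we have
$$\varepsilon_0^2=D^{-160}\qquad\text{and}\qquad \varepsilon_{j+1}^2=\varepsilon_j^{a_j}. \tag{5}$$

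A repair at level $j$ retracts a ball of radius $3\rho_j$. Starting from $F_0$, we define two families of events recursively:

- **Marks.** The event $M_j(v,U)$ occurs if $F_j\big(v,\,U\cup N_{3\rho_j}(K)\big)$ occurs for some $K\subseteq V$ with $|K|<a_j$. In words, $v$ is marked if it fails now, or if fewer than $a_j$ repairs could make it fail.
- **Collisions.** The event $F_{j+1}(v,U)$ occurs if $N_{4\rho_j}(v)$ contains a $2\rho_j$-separated set of $a_j$ nodes $u$, each of which satisfies $M_j(u,U)$.

Let $J$ be the smallest positive integer with $a_J\ge\nu$, and put $\sigma:=26\rho_J$. Then $2^J\le2\log_2\nu$, so that
$$J=O(\log\log\log n)\qquad\text{and}\qquad \ln\nu\le\sigma=O\big((\log\log n)^{\log_25}\big). \tag{6}$$

> **Algorithm 1: Multiple Jump Retraction**
>
> **Input:** An instance of the local lemma that satisfies (1).
>
> 1. Every node $v$ samples $X_v$. Set $U_J:=\emptyset$.
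> 2. For $j=J-1,\dots,0$, carry out lines 3–5.
> 3. Compute in parallel the marked set $A_j:=\{v: M_j(v,U_{j+1})\text{ occurs}\}$.
> 4. Find a maximal $2\rho_j$-separated set $S_j\subseteq A_j$, using Lemma 2.2(i) with $W=N_{2\rho_j}(A_j)$.
> 5. Jump to $U_j:=U_{j+1}\cup N_{3\rho_j}(S_j)$.
> 6. Retract $U_0$ and reassign its variables, using Lemma 2.2(ii) with $W=N_1(U_0)$.
>
> **Output:** Values for all variables.

We call the nodes of $S_j$ the *centers* of level $j$. A mark anticipates the effect of up to $a_j-1$ nearby repairs, so simultaneous repairs do no harm unless $a_j$ of them collide. The larger balls, which are retracted earlier, ensure that this never happens.

### 3.2 Theoretical Support

We first consider one jump in isolation, and then the jumps together.

**A single jump:** The first theorem shows that a multiple jump can go wrong only through a collision, and that collisions again form a test. It is proved in Supplementary Material A.2.

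**Theorem 3.1 (Single jump).** *For every $j\ge0$, the following statements hold.*

*(i) The family $F_j$ is a test with radius $\rho_j$ and error $\varepsilon_j^2$.*

*(ii) The family $M_j$ is a test with radius $\rho_j$ and error $D^{-4\rho_j}\varepsilon_j$.*

*(iii) Fix any outcome of $X$, and suppose that $U$ passes $F_{j+1}$. Let $S$ be a maximal $2\rho_j$-separated subset of $\{v:M_j(v,U)\text{ occurs}\}$. Then $U\cup N_{3\rho_j}(S)$ passes $F_j$.*

By (5), marks of probability at most $\varepsilon_j$ collide with probability at most $\varepsilon_j^{a_j}$. In passing to the next level, the radius grows by a factor of five, while the threshold $a_j$ is squared up to a constant. This is why $O(\log\log\log n)$ levels suffice. Part (iii) is deterministic, so it also applies to sets $U$ that depend on $X$.

**The sequence of jumps:** It remains to show that the retracted set is sparse. This needs care, because the marks at one level depend on the random balls chosen at higher levels. The proof of the next theorem is in Supplementary Material A.3.

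**Theorem 3.2 (Sequence of jumps).** *With probability at least $1-4n^{-\kappa-1}$ over $X$, the following statements hold for every possible choice of the maximal sets in line 4.*

*(i) The set $U_0$ is safe.*

*(ii) The sets $N_{2\rho_j}(A_j)$, for $0\le j<J$, and the set $N_1(U_0)$ are $\sigma$-scattered.*

Our main result follows.

**Theorem 3.3 (Main result).** *For every $d\ge2$ and every instance with $p(d+1)^{164}\le1$, Algorithm 1 finds an assignment that avoids all bad events in $O((\log\log n)^{5.33})$ rounds, with high probability. The implied constant depends only on $\kappa$.*

*Proof.* Suppose that the event in Theorem 3.2 holds. The set $A_j$ depends only on $X$ and on the choices at higher levels. Hence, each of the $J+1$ calls to Lemma 2.2 satisfies the hypotheses of that lemma, and all calls succeed with high probability. By Lemma 2.2(ii), the output avoids all bad events.

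By induction on $j$, a node can evaluate $F_j$ from the instance, $X$ and $U$ within distance $2\rho_j$, and $M_j$ from those within distance $4\rho_j$. Indeed, $F_{j+1}$ then needs distance $8\rho_j\le2\rho_{j+1}$. Lines 3 and 5 therefore take $O(\rho_j)$ rounds. By (6), the total number of rounds is at most
$$(J+1)\,\sigma\,(\log\log n)^{3+o(1)}\le(\log\log n)^{3+\log_25+o(1)}.$$
Finally, $3+\log_25<5.33$. ∎

### 3.3 Additional discussion and results

**Relation to Multiple Jump MCMC:** With Vogels et al. (2026) we share the pattern of moving simultaneously, isolating coinciding moves as a higher-order error, and letting the jump probability decay. We use none of their theorems, whose constants depend on the dimension. Our estimate is local instead, since only repairs near a common node count as coinciding. We also execute the sequence $\varepsilon_j$ in reverse, so that each jump removes the error of the next one in advance.

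**Relation to earlier shattering algorithms:** Marking an event that would fail under some retraction is an existing idea. It underlies the fragility of Ghaffari, Harris and Kuhn (2018) and the resilience of Davies (2023). Chang et al. (2020) guard against a bounded number of retracted neighbors, and control the resulting contagion on trees. Sorting rare faults into a hierarchy of growing scales goes back to Gács (1986).

What we add is the recursion of Theorem 3.1. A ball is described by a single center, however it cuts through the neighborhood of an event. The union bound in the definition of a mark is therefore affordable in every graph and at every level.

**What is not proved:** We do not obtain the bound $O(\log\log n)$ that Chang and Pettie (2019) conjectured for bounded degree. We also do not reach the sharp criterion $ep(d+1)\le1$. The algorithm uses large messages and heavy local computation, and its guarantee is asymptotic, so we report no experiments.

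## 4 Applications

We give two consequences of Theorem 3.3. In both, $G'$ is a communication network with $n$ nodes and maximum degree at most $\Delta\ge2$.

**Vertex splitting:** The aim is to divide the nodes into $q$ classes such that every neighborhood is divided almost evenly. Halldórsson, Maus and Nolin (2022) give a fast algorithm whose running time grows with the inverse of the permitted relative deviation. We reach the deviation given by the local lemma at no such cost.

**Corollary 4.1.** *Let $2\le q\le\Delta$ and $\gamma:=700\big(\sqrt{(\Delta/q)\ln\Delta}+\ln\Delta\big)$. In $O((\log\log n)^{5.33})$ rounds, one can find with high probability a partition of $G'$ into $q$ classes such that every node $v$ has $\deg(v)/q\pm\gamma$ neighbors in each class.*

*Proof.* Let each node choose a class uniformly at random, and let $B_v$ be the event that the requirement fails at $v$. Bernstein's inequality gives
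$$\Pr(B_v)\le2q\exp\left(-\frac{\gamma^2}{2\Delta/q+2\gamma/3}\right)\le 2q\,\Delta^{-525}\le\Delta^{-523}.$$
We may take $d=\Delta^2$, so that $D\le\Delta^3$ and (1) holds. One round in the dependency graph costs two rounds in $G'$. ∎

**Error reduction:** Chang and Pettie (2019) use the local lemma to turn an algorithm that rarely errs at each node into one that errs nowhere. With earlier shattering algorithms, the overhead grows polynomially in the number of nodes that the given algorithm inspects. Theorem 3.3 removes this dependence.

**Corollary 4.2.** *Consider a problem on $G'$ whose solutions are checked within radius $r\ge1$ of each node. Suppose that a $t$-round algorithm, using finitely many random bits, fails each check with probability at most $(\Delta+1)^{-328(t+r)}$. Then the problem can be solved with high probability in $O((t+r)(\log\log n)^{5.33})$ rounds.*

*Proof.* Take the random strings of the nodes as the variables, and let $B_v$ be the failure of the check at $v$. Two such events share a variable only if their nodes are within distance $2(t+r)$. We may thus take $D=(\Delta+1)^{2(t+r)}$, and (1) holds. Use Theorem 3.3 to choose the strings, and then run the given algorithm with them. ∎

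## 5 Conclusion

This article shows that the distributed local lemma, under a polynomial criterion, can be solved in $\mathrm{poly}(\log\log n)$ rounds at every degree. The algorithm makes its repairs simultaneously and handles their collisions recursively. Several questions remain.

First, the exponent $5.33$ can probably be lowered. Of this exponent, $\log_25$ comes from the geometry of a jump and $3$ comes from Lemma 2.2, so progress on either part would improve Theorem 3.3.

Second, we have not optimized the constant $164$. Our recursion only gains when the initial threshold $a_0$ exceeds ten, so a criterion close to $ep(d+1)\le1$ seems to need a further idea.

Lastly, it would be useful to know for which families of events the marks can be computed with short messages and in polynomial time.

## Supplementary Material A: Proofs

### A.1 Preliminary lemmas

We use four published results about the LOCAL model.

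- **(R1) Ruling sets** (Gfeller and Vicari, 2007; Schneider, Elkin and Wattenhofer, 2013). In a graph with at most $n$ nodes, $O(\log\log n)$ rounds suffice to find, with high probability, an independent set that is within distance $O(\log\log n)$ of every node.
- **(R2) Network decomposition** (Ghaffari and Grunau, 2024). Consider a graph with at most $\nu$ nodes and identifiers of $O(\log\nu)$ bits. A deterministic algorithm colors it with $O(\log\nu)$ colors in $(\log\nu)^{2+o(1)}$ rounds, such that any two nodes joined by a monochromatic path are at distance $O(\log\nu)$.
- **(R3) Color reduction** (Linial, 1992). In a graph of maximum degree $\Delta$, one round turns a proper $k$-coloring into a proper $O(\Delta^2\log k)$-coloring.
- **(R4) Resampling** (Chung, Pettie and Su, 2017). Suppose that an instance has at most $m$ events, each of probability at most $\theta$, with degree at most $d$ and $e\theta d^2<1$. Then it is solved with probability at least $1-1/m$ in $O(1+\log m/\log(1/(e\theta d^2)))$ rounds.

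The arguments in this subsection are standard (Barenboim et al., 2016; Ghaffari, Kuhn and Maus, 2017; Ghaffari, Harris and Kuhn, 2018). We include them because the components of our sets can be large, so that bounds in terms of component size would depend on $d$.

A *sequential procedure with range $\tau$* on $G[W]$ visits each node once, in an arbitrary order. At each visit, it reads the inputs and states within distance $\tau$ in $G[W]$, and writes the state of the visited node.

**Lemma A.1.** *Let $W$ be $\sigma$-scattered, and let $\tau=O(\sigma)$. With high probability, the outcome of a sequential procedure with range $\tau$, for some order of the visits, can be computed in $\sigma(\log\log n)^{3+o(1)}$ rounds.*

*Proof.* All distances between nodes of $W$ are taken in $G[W]$.

1. **Cells.** Apply (R1) to the graph that joins nodes of $W$ at distance at most $\sigma$. This gives *rulers* with pairwise distances greater than $\sigma$, such that every node of $W$ is within distance $\lambda=O(\sigma\log\log n)$ of a ruler. Each node joins the cell of a nearest ruler.

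   Let $H$ be the graph on the rulers in which two rulers are adjacent if their cells are within distance $\tau$. Since $W$ is $\sigma$-scattered, every component of $H$ has fewer than $\nu$ nodes. One round in $H$ costs $O(\lambda)$ rounds in $G$.

2. **Decomposition.** Let $t_1$ be the running time in (R2), let $t_2$ be its distance bound, and put $t:=t_1+t_2+2$. Apply (R3) to the $2t$-th power of $H$, starting from the identifiers. This gives labels from a range of size $O(\nu^2\log n)=O(\nu^3)$ that are distinct within distance $2t$ in $H$.

   Run (R2) on $H$ with these labels as identifiers. To see that the result is valid, fix a ruler $x$. The labels within distance $t$ of $x$ are distinct, so they extend to distinct labels on its whole component. This relabeling does not change the outputs within distance $t_2+1$ of $x$. Those outputs determine whether the guarantee of (R2) holds at $x$.

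3. **Execution.** Treat the colors one after another. Each monochromatic component of $H$ gathers its cells and everything within distance $\tau$ of them, and visits the nodes of its cells in any order. The cells of two distinct components of the same color are more than $\tau$ apart, so neither reads a state that the other writes. The outcome is therefore that of a sequential execution.

Steps 2 and 3 take $(\log\nu)^{2+o(1)}$ rounds in $H$. Multiplying by $O(\lambda)$ proves the lemma. ∎

*Proof of Lemma 2.2.* For (i), let a visited node of $A$ join the set if no node within distance $r$ has joined before. Since $N_r(A)\subseteq W$, the relevant balls are the same in $G$ and in $G[W]$. This is a sequential procedure with range $r$, and Lemma A.1 applies.

For (ii), condition on the variables that are not retracted. An event outside $W$ has no retracted variable. Its conditional probability is thus $0$ or $1$, and it is $0$ because $U$ is safe. The events in $W$ form an instance with probabilities at most $\theta=D^{-4}$, whose dependency graph is a subgraph of $G[W]$. Note that $e\theta d^2\le1/D$.

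In each component of $G[W]$, a maximal set with pairwise distances greater than $\sigma$ has fewer than $\nu$ nodes. By (2), the component has at most $m:=\nu D^\sigma$ nodes. Apply (R4) with the bound $m^2$. It takes
$$\ell=O(1+\log m/\log D)=O(\sigma)$$
rounds, and it fails on a given component with probability at most $m^{-2}$.

We now remove the randomness. Give each variable the value output by the node to which it is assigned, and let $Y_v$ indicate that $B_v$ then occurs. On each component, we have $\mathbb E\sum_vY_v\le m\cdot m^{-2}<1$. Each $Y_v$ depends only on the random strings within distance $\ell+1$ of $v$.

Visit the nodes of $W$, and fix the random string of each so that the conditional expectation of $\sum_vY_v$ does not increase. Only nearby terms are affected, so this is a sequential procedure with range $O(\ell)$. Lemma A.1 applies. At the end, the sum on each component is an integer smaller than one, and hence zero. Running (R4) with the fixed strings gives the required values. ∎

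### A.2 Proof of Theorem 3.1

We prove (i) and (ii) together by induction, and then (iii). For $j=0$, statement (i) follows from Lemma 2.1 and (5). Assume now that (i) holds for $j$, and write $\rho=\rho_j$, $a=a_j$ and $\varepsilon=\varepsilon_j$.

1. **Marks form a test.** For each $K$, the event $F_j(v,U\cup N_{3\rho}(K))$ depends on $U$ and $X$ only inside $N_\rho(v)$. It does not occur if $N_\rho(v)\subseteq U$. Hence, $M_j$ satisfies (T1) and (T2) with radius $\rho$.

   A node outside $N_{4\rho}(v)$ contributes nothing to $N_{3\rho}(K)\cap N_\rho(v)$. By (T1), we may therefore restrict to $K\subseteq N_{4\rho}(v)$. By (2), the number of such sets with $|K|<a$ is at most
   $$(|N_{4\rho}(v)|+1)^{a-1}\le D^{4\rho(a-1)}=D^{-4\rho}\varepsilon^{-1}.$$
   For fixed $U$ and $K$, the set $U\cup N_{3\rho}(K)$ is fixed, so (T3) applies to it. A union bound gives
   $$\Pr(M_j(v,U))\le D^{-4\rho}\varepsilon^{-1}\cdot\varepsilon^2=D^{-4\rho}\varepsilon .$$
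   This proves (ii) for $j$.

2. **Collisions form a test.** The event $F_{j+1}(v,U)$ is determined by the marks in $N_{4\rho}(v)$. Each of these depends on $U$ and $X$ only inside $N_{5\rho}(v)$, and none occurs if $N_{5\rho}(v)\subseteq U$. This gives (T1) and (T2) with radius $5\rho=\rho_{j+1}$.

   The nodes of a $2\rho$-separated set have disjoint balls of radius $\rho$. For fixed $U$, their marks are therefore independent. There are at most $D^{4\rho a}$ sets of $a$ nodes in $N_{4\rho}(v)$. Using (5), we obtain
   $$\Pr(F_{j+1}(v,U))\le D^{4\rho a}\big(D^{-4\rho}\varepsilon\big)^a=\varepsilon^a=\varepsilon_{j+1}^2 .$$
   This proves (i) for $j+1$ and completes the induction.

3. **The jump is correct.** Let $U$ and $S$ be as in (iii), put $U':=U\cup N_{3\rho}(S)$, and fix a node $v$.

   Suppose first that $M_j(v,U)$ occurs. By maximality, some node of $S$ is within distance $2\rho$ of $v$. Then $N_\rho(v)\subseteq U'$, so $F_j(v,U')$ does not occur, by (T2).

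   Suppose next that $M_j(v,U)$ does not occur, and put $K:=S\cap N_{4\rho}(v)$. This set is $2\rho$-separated and consists of marked nodes. Since $F_{j+1}(v,U)$ does not occur, we have $|K|<a$. As $v$ is not marked, $F_j(v,U\cup N_{3\rho}(K))$ does not occur. The sets $U\cup N_{3\rho}(K)$ and $U'$ agree on $N_\rho(v)$. By (T1), $F_j(v,U')$ does not occur either. ∎

### A.3 Proof of Theorem 3.2

A *labeled set* is a set $Z\subseteq V$ together with a level $j(z)\in\{0,\dots,J-1\}$ for each $z\in Z$. We write $\rho_z:=\rho_{j(z)}$, and define
$$w(Z):=\sum_{z\in Z}\rho_z,\qquad U^Z_z:=\bigcup_{y\in Z:\ j(y)>j(z)}N_{3\rho_y}(y).$$
We call $Z$ *realized* if the balls $N_{\rho_z}(z)$, $z\in Z$, are pairwise disjoint, and $M_{j(z)}(z,U^Z_z)$ occurs for every $z\in Z$.

For a fixed labeled set, the sets $U^Z_z$ are not random. If the balls are disjoint, the marks are independent by (T1). Theorem 3.1(ii) and $a_j\ge20$ then give
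$$\Pr(Z\text{ is realized})\le\prod_{z\in Z}\varepsilon_{j(z)}\le D^{-80w(Z)}. \tag{7}$$

1. **The retracted set is safe.** By Theorem 3.1(i), the empty set fails to pass $F_J$ with probability at most
   $$n\varepsilon_J^2\le ne^{-a_J}\le ne^{-\nu}\le n^{-\kappa-1}.$$
   Otherwise, Theorem 3.1(iii) shows in turn that $U_j$ passes $F_j$ for $j=J-1,\dots,0$. This proves (i).

2. **Large witnesses are unlikely.** A *witness* is a pair $(T,Z)$, where $T\subseteq V$ is connected in $G$, and $Z\subseteq T$ is a realized labeled set with $|T|\le20w(Z)$.

   Fix a connected set $T$ with $t$ nodes. For $Z$ with $t\le20w(Z)$, the bound (7) is at most $D^{-3t}D^{-20w(Z)}$. Summing over all labeled subsets of $T$, the probability that $T$ belongs to a witness is at most
   $$D^{-3t}\Big(1+\sum_{j\ge0}D^{-20\rho_j}\Big)^t\le\big(2D^{-3}\big)^t .$$
   A connected set of $t$ nodes is traced by a walk of $2(t-1)$ steps around a spanning tree, so there are at most $nd^{2t}$ such sets. Hence, a witness with $|T|\ge\nu$ exists with probability at most
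   $$\sum_{t\ge\nu}n\big(2d^2D^{-3}\big)^t\le n\sum_{t\ge\nu}(2/3)^t\le3n^{-\kappa-1}.$$
   From now on, assume that there is no such witness. This is a property of $X$ alone, and the remaining steps are deterministic.

3. **The centers are realized.** Fix any choice of the sets in line 4. Let $Z$ consist of all centers, labeled by their levels. For $z\in S_j$, we have $U^Z_z=U_{j+1}$, so the required mark occurs.

   Centers of the same level have disjoint balls because $S_j$ is $2\rho_j$-separated. Now let $z\in S_j$ and $y\in S_i$ with $i>j$. Since $z$ is marked, (T2) shows that $N_{\rho_j}(z)$ is not contained in $U_{j+1}$, and thus not in $N_{3\rho_i}(y)$. The distance between $y$ and $z$ therefore exceeds $3\rho_i-\rho_j\ge\rho_i+\rho_j$. In particular, no node is a center at two levels, and $Z$ is realized.

   Call $Z'\subseteq Z$ *closed* if it contains every $y\in Z$ for which some $z\in Z'$ has $j(z)<j(y)$ and $\operatorname{dist}_G(y,z)\le3\rho_y+\rho_z$. If $Z'$ is closed and $z\in Z'$, then $U^{Z'}_z$ and $U^Z_z$ agree on $N_{\rho_z}(z)$. By (T1), every closed subset of $Z$ is realized.

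4. **Every node is close to a center.** Let $W$ be one of the sets in (ii). We claim that every $v\in W$ is joined to some center $o(v)\in Z\cap W$ by a path in $G[W]$ of length at most $4\rho_{o(v)}$.

   The set $W=N_1(U_0)$ is the union of the balls $N_{3\rho_z+1}(z)$, so the claim holds for it. If $W=N_{2\rho_j}(A_j)$, then $v$ is within distance $2\rho_j$ of some $u\in A_j$. By maximality, $u$ is within distance $2\rho_j$ of a node of $S_j$. Both shortest paths lie in $N_{2\rho_j}(u)\subseteq W$, which proves the claim.

5. **A large component contains a tree of centers.** Suppose that a component of $G[W]$ contains nodes $v_1,\dots,v_\nu$ whose pairwise distances in $G[W]$ exceed $\sigma=26\rho_J$. By Step 4, the centers $o(v_1),\dots,o(v_\nu)$ have pairwise distances greater than $18\rho_J$ in $G[W]$. We call them *terminals*.

   Let $\Gamma$ be the graph on $Z\cap W$ that joins $y$ and $z$ if their distance in $G[W]$ is at most $4\rho_y+4\rho_z+1$. If $u$ and $v$ are adjacent in $G[W]$, then $o(u)$ and $o(v)$ are equal or adjacent in $\Gamma$. Hence, all terminals lie in one component of $\Gamma$.

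   Take a minimal subtree of $\Gamma$ that contains the terminals, and let $Z_1$ be its set of nodes. Every leaf is a terminal, so the degrees in this tree satisfy
   $$\sum_{z\in Z_1}\max\{\deg(z)-2,\,0\}\le\nu-2 .$$
   Replace each edge of the tree by a shortest path in $G[W]$, and let $T_1$ be the set of nodes on these paths. The path for an edge $yz$ has length at most $\tfrac92(\rho_y+\rho_z)$. Since $T_1$ is connected, it follows that
   $$|T_1|\le1+\tfrac92\sum_{z\in Z_1}\deg(z)\rho_z\le9w(Z_1)+\tfrac92\nu\rho_J. \tag{8}$$

   On the other hand, consider the balls of radius $9\rho_J$ in $G[T_1]$ around the terminals. They are pairwise disjoint. Each has at least $9\rho_J$ nodes, because $G[T_1]$ is connected and contains a terminal outside that ball. Thus $|T_1|\ge9\nu\rho_J$. Substituting this into (8) gives
   $$\nu\le|T_1|\le18w(Z_1).$$

6. **Closing the tree gives a witness.** Start from $(T,Z')=(T_1,Z_1)$. While $Z'$ is not closed, there are $y\in Z\setminus Z'$ and $z\in Z'$ with $j(z)<j(y)$ and
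   $$\operatorname{dist}_G(y,z)\le3\rho_y+\rho_z\le4\rho_y .$$
   Add $y$ to $Z'$, and add a shortest path from $z$ to $y$ to $T$. The set $T$ stays connected and gains at most $4\rho_y$ nodes, while $w(Z')$ gains $\rho_y$. The inequalities $\nu\le|T|\le18w(Z')$ are therefore preserved.

   When the process stops, $Z'$ is closed, and so it is realized by Step 3. Then $(T,Z')$ is a witness with $|T|\ge\nu$, which contradicts Step 2. Hence, $W$ is $\sigma$-scattered.

The exceptional events in Steps 1 and 2 have total probability at most $4n^{-\kappa-1}$. ∎
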